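\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\sn}{\mathsf{n}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
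\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\mon}{mon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}

\title[Mixed Hodge polynomials of wild character varieties]{Zonotopal algebras, Macdonald polynomials, and mixed Hodge polynomials of wild character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Hausel, Mereb and Wong that expresses the mixed Hodge polynomial of a generic wild $\mathrm{GL}_n$ character variety through Macdonald polynomials, in every rank and genus and for any number of poles.
We show that raising the order of a pole has the same effect on cohomology as adding a puncture with unipotent monodromy.
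We then compute the weight filtration of the resulting varieties, together with a symmetric group action, by counting bundles with a nilpotent endomorphism and a section.
For a single pole on the sphere this produces a bigraded $S_n$-module whose pure part is the central zonotopal algebra of a complete multigraph, and hence a two-parameter deformation of the corresponding Donaldson--Thomas invariants.
\end{abstract}

\maketitle

\section{Introduction}

The objects of this article are meromorphic connections of rank $n$ on a compact Riemann surface of genus $g$.
Once their formal types at the poles are fixed, their monodromy and Stokes matrices form an affine variety $\mc{M}$, the \emph{wild character variety} \cite{Bo14}.
The cohomology of $\mc{M}$ carries two gradings, by degree and by weight, and we determine both.

Our way into this problem is the work of Reineke, Rhoades and Tewari \cite{RRT}.
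They identify the quantum Donaldson--Thomas (DT) invariants of a symmetric quiver with enough loops with the invariants of a symmetric group in the zonotopal algebra $\mc{P}(\Gamma)$ of a graph $\Gamma$, which is the cohomology of a toric quiver variety.
For the complete multigraph $K_n^m$, that variety is an open subset of the space of connections on $\bP^1$ with one pole of order $m+2$ \cite{HY}.
Macdonald theory appears in \cite[\S5.3]{RRT} with one of its two parameters specialized.
A conjecture of Hausel, Mereb and Wong \cite{HMW} predicts that the other parameter records the weights on the whole moduli space.

\subsection{Discussion of main results}

Suppose that there are $k\ge1$ poles, that the $j$th has order $r_j+1$, and that its leading term is regular semisimple if $r_j>0$.
Put $r=\sum r_j$.
Let $\mu^j\vdash n$ list the eigenvalue multiplicities of the (semisimple) monodromy if $r_j=0$, and put $\mu^j=(1^n)$ otherwise.
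Write
\[
WH(\mc{M};y,t)=\sum_{i,a}\dim\gr^W_{2i}H_c^a(\mc{M})\,y^it^a .
\]
The function $\bH_{n,k}(z,w)$ below, symmetric in each of $k$ alphabets, is a plethystic logarithm of a sum of products of Macdonald polynomials; see \eqref{eq:H}.

\begin{theorem}[restatement of Theorem~\ref{thm:wild}]
\label{thm:main1}
For generic formal monodromies, the cohomology of $\mc{M}$ is of Hodge--Tate type and
\[
WH(\mc{M};y,t)=(yt^2)^{\frac12\dim\mc{M}}\Big\langle \bH_{n,k+r}\big(-t\sqrt y,\,1/\sqrt y\big),\ \prod_{j\le k}h_{\m\mu^j}[X_j]\prod_{j>k}e_n[X_j]\Big\rangle .
\]
\end{theorem}

This is the conjecture of \cite{HMW}, where the specialization $t=-1$ is proved.
Diaconescu, Donagi and Pantev gave a string-theoretic derivation \cite{DDP}.
For $r=0$ it reduces to the conjectures of \cite{HRV,HLRV}.
There the specialization $y=1$ is due to Mellit \cite{Me}, and Schiffmann and Vasserot recently determined the pure part in the setting of \cite{HRV}; see \cite{SV}.
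Like the conjecture, our theorem does not cover leading terms with repeated eigenvalues.

The factors $e_n$ suggest that each unit of $r$ behaves like an extra puncture.
Our second result explains this.
Let $B=TU$ be the upper triangular subgroup of $G=\mathrm{GL}_n(\bC)$, let $U^-$ be opposite to $U$, and let $\mc{U}$ be the variety of all unipotent matrices.

\begin{theorem}[restatement of Theorem~\ref{thm:twist}]
\label{thm:main2}
The direct images with compact support of the constant sheaves under
\[
\mc{U}\to G/U,\quad u\mapsto uU,\qquad\text{and}\qquad U\times U^-\to G/U,\quad (u_+,u_-)\mapsto u_+u_-U,
\]
are isomorphic as $B$-equivariant complexes of mixed Hodge modules.
\end{theorem}

The underlying numerical identity goes back to Kawanaka \cite{Ka}, and a monodromic relative appears in \cite{BT}.
Trinh \cite{Tr} conjectured that $\mc{U}\cap\gamma B$ and $UU^-\cap\gamma B$ are homotopy equivalent for all $\gamma\in G$, and proved an analogue in equivariant cohomology.
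Pushing Theorem~\ref{thm:main2} forward to $G/B$ gives the weight-preserving isomorphism of compactly supported cohomology that he predicted, for $\mathrm{GL}_n$.

Theorem~\ref{thm:main2} realizes $H_c^*(\mc{M})$ as an isotypic component in the cohomology of a tame variety with $k+r$ flags.
We therefore need the weights of that variety together with an action of $S_n^{k+r}$, and we compute them in Theorem~\ref{thm:equivariant}.
The deepest input is the description of the perverse filtration by Hausel, Mellit, Minets and Schiffmann \cite{HMMS}.
Together with the Macdonald formula of \cite{MY,MS}, it reduces the problem to counting Higgs bundles with generic residues and a section.

Chuang, Diaconescu and Pan proposed that such pairs should govern the weights \cite{CDP}.
We count them by passing to nilpotent endomorphisms, in the manner of \cite{CBVdB,Sch,MSch}, and then peeling off the section by repeated use of Serre duality.
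The section plays the part of the mirabolic Eisenstein series in the trace formula of Jacquet and Zagier \cite{JZ}.
The idea of identifying local factors by a computation on $\bP^1$ is Mellit's \cite{Me}.

\smallskip
\noindent\textbf{Outline of the article.}
Section~\ref{sec:background} fixes notation.
Section~\ref{sec:count} contains the count over finite fields, and Section~\ref{sec:weights} converts it into a statement about weights.
Theorems~\ref{thm:main1} and~\ref{thm:main2} are proved in Section~\ref{sec:twist}.
In Section~\ref{sec:applications} we return to zonotopal algebras.

\section{Macdonald polynomials and character varieties}
\label{sec:background}

\subsection{Symmetric functions}

We use plethystic notation and the Hall inner product.
A cell of a partition $\lambda$ has arm $a$, leg $l$ and hook length $h=a+l+1$; products over $\lambda$ run over its cells.
Put $\sn(\lambda)=\sum_i(i-1)\lambda_i$ and
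\[
M=(1-q_1)(1-q_2),\qquad B_\lambda=\sum_{(i,j)\in\lambda}q_1^{j-1}q_2^{i-1},\qquad c_\lambda=\prod_\lambda\frac1{(q_1^{a+1}-q_2^l)(q_1^a-q_2^{l+1})} .
\]
Let $D_0f=f[X+M/u]\Exp[-uX]\big|_{u^0}$.
The modified Macdonald polynomials $\tH_\lambda[X;q_1,q_2]$ satisfy \cite{GHT}
\begin{gather}
\sum_\lambda c_\lambda\tH_\lambda[X]\tH_\lambda[Y]=\Exp[-XY/M],\qquad D_0\tH_\lambda=(1-MB_\lambda)\tH_\lambda,\label{eq:cauchy}\\
\tH_\lambda[1]=1,\qquad \tH_\lambda[-1]=(-1)^{|\lambda|}q_1^{\sn(\lambda')}q_2^{\sn(\lambda)} .\label{eq:special}
\end{gather}
Moreover $q_2^{-\sn(\lambda)}\tH_\lambda$ is a polynomial in $q_1$ and $q_2^{-1}$ with constant term $s_\lambda$.

Taking $(q_1,q_2)=(z^2,w^2)$, define $\Omega_k$ and $\bH_{n,k}$ by
\begin{equation}
\label{eq:H}
\Omega_k=\sum_\lambda c_\lambda\prod_\lambda(z^{2a+1}-w^{2l+1})^{2g}\prod_{j=1}^k\tH_\lambda[X_j],\qquad
\sum_{n\ge1}\bH_{n,k}(z,w)=-M\Log\Omega_k,
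\end{equation}
where $\bH_{n,k}$ has degree $n$ in each alphabet.
It is symmetric in $z$ and $w$.

\subsection{Character varieties}
\label{subsec:varieties}

Fix $\xi=(\xi_1,\dots,\xi_k)\in T^k$.
We always assume that $\xi$ is \emph{generic}.
This means that the product of all $kn$ diagonal entries is $1$, and that for $0<n'<n$ no product formed from $n'$ entries of each $\xi_j$ is $1$.
Given $G$-varieties $Y_j$ with conjugation-equivariant maps $\mon\colon Y_j\to G$, put
\[
\mc{M}(Y_1,\dots,Y_k)=\Big\{(A_i,B_i,y_j)\in G^{2g}\times\prod_jY_j\ \Big|\ \prod_i[A_i,B_i]\prod_j\mon(y_j)=1\Big\}\Big/\mathrm{PGL}_n .
\]
In all the cases below, genericity makes the action free.

The wild character variety $\mc{M}$ is obtained as follows \cite{Bo14,HMW}.
If $r_j=0$, then $Y_j$ is the conjugacy class of $\xi_j$.
If $r_j>0$, then
\[
Y_j=G\times^T(U^-\times U)^{r_j},\qquad \mon(\gamma,S_1,\dots,S_{2r_j})=\gamma\,S_1\cdots S_{2r_j}\,\xi_j\gamma^{-1}.
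\]
We have $\dim\mc{M}=2+(2g-2)n^2+rn(n-1)+\sum_j\big(n^2-\sum_i(\mu^j_i)^2\big)$.

The \emph{flagged} variety $\tM(\xi)$ is obtained from $\tY(\xi_j)=G\times^B\xi_jU$.
It classifies local systems with a monodromy-stable full flag at each puncture, on whose graded pieces the monodromy acts by $\xi_j$.
These local systems are irreducible, so the defining equation is submersive even when the conjugacy classes of the local monodromies are held fixed; see \cite[\S2.1]{HLRV}.
Hence $\tM(\xi)$ is smooth over $\prod_j[\xi_jU/B]$.
Its dimension is $2\bar g$, where
\[
\bar g=1+n^2(g-1)+k\tbinom n2 .
\]

We recall the Springer theory that we need \cite{BM}.
The stabilizer $S_{\xi_j}\subset S_n$ acts on $\mon_*\bQ_{\tY(\xi_j)}$.
The action respects products, and permutes the Chern classes of the graded pieces of the flag.
The sign component is the constant sheaf on the conjugacy class of $\xi_j$, shifted and twisted by $[-2\delta_j](-\delta_j)$, where $\delta_j$ is the number of pairs of equal entries of $\xi_j$.
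For $\xi_j=1$ the invariant component is $\bQ_{\mc{U}}$, and $\mc{U}$ is rationally smooth.

\begin{example}
Take $g=0$, $k=1$ and $n=2$.
The pairing in Theorem~\ref{thm:main1} is
\[
\frac{z^{2r}}{(z^2-1)(z^2-w^2)}+\frac{w^{2r}}{(w^2-1)(w^2-z^2)}+\frac1{(z^2-1)(w^2-1)}=h_{r-2}(1,z^2,w^2).
\]
For $r=3$ we get $WH=y^2t^4+yt^2+t^2$, which is the mixed Hodge polynomial of the Painlev\'e~II surface.
\end{example}

\section{Counting bundles with a section}
\label{sec:count}

In this section $C$ is a smooth projective geometrically connected curve of genus $g$ over $\bF_q$, and $D=o_1+\dots+o_k$ is a sum of distinct rational points.
We write the zeta function as $\zeta_C(u)=\prod_{i=1}^{2g}(1-\alpha_iu)\big/(1-u)(1-qu)$.
All series are truncated in ranks above $n$.

Fix an effective line bundle $L$ with $H^1(L\otimes\omega_C(D)^{-i})=0$ for $0\le i<n$.
Call a vector bundle $E$ \emph{admissible} if $H^1(E\otimes L)=0$.
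In each rank, admissible bundles have degree bounded below and are finite in number in each degree.

For a nilpotent endomorphism $\phi$ of a finite vector space, let $\fl(\phi)$ be the symmetric function in which the coefficient of $m_\mu$ is the number of $\phi$-stable flags of type $\mu$.
Summing over isomorphism classes of admissible bundles $E$ with a nilpotent endomorphism $\phi$, put
\[
A=\sum_{(E,\phi)}\frac{y^{\chi(E)}}{|\Aut(E,\phi)|}\prod_j\fl(\phi_{o_j})[X_j].
\]
Let $A^+$ be the same sum with the extra factor $|H^0(E)|$, and put $Z=A^+/A$.

\begin{theorem}
\label{thm:Z}
We have
\[
Z=\sum_\lambda y^{(1-g)(|\lambda|+2\sn(\lambda))}\prod_\lambda\zeta_C(q^ay^h)\prod_{j=1}^k\tH_\lambda[X_j;qy,y^{-1}].
\]
\end{theorem}

\subsection{Peeling off the section}

Fix $N>n$ and give each alphabet $N$ letters $x_0,\dots,x_{N-1}$.
Extend the indexing by $x_{a+N}=yx_a$.

A bundle with an $N$-step flag at each $o_j$ is a \emph{parabolic bundle}, or equivalently a vector bundle on the $N$th root stack of $(C,D)$.
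Coherent sheaves on that stack form a hereditary category, with Serre duality given by
\[
\omega=\omega_C(D)\otimes\mc{O}(-\tfrac1ND).
\]
The weight $\wt(E)$ of a parabolic bundle is $y^{\chi}$ times the monomials recording the types of its flags.
It is multiplicative in exact sequences, and the twist by $\mc{O}(\frac aNo_j)$ of an ordinary line bundle contributes $x_a$ at $o_j$.
Here $\chi$, $H^0$ and admissibility refer to the underlying bundle.
Then $A=\sum\wt(E)/|\Aut E|$, summed over admissible \emph{pairs}, by which we mean parabolic bundles with a nilpotent endomorphism $\phi$.

\begin{lemma}
\label{lem:chains}
There are series $\zeta_\lambda(q,y)\in1+y\bZ[[y]]$, and polynomials $G_\lambda$ in $x_0,\dots,x_{N-1}$ over $\bQ((y))$, homogeneous of degree $|\lambda|$, which depend on $q$ but not on $(C,D)$, such that
\[
Z=\sum_\lambda y^{(1-g)(|\lambda|+2\sn(\lambda))}\prod_{o\in|C|}\zeta_\lambda(q^{\deg o},y^{\deg o})\prod_jG_\lambda[X_j].
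\]
The coefficient of $x_0^{|\lambda|}$ in $G_\lambda$ is $1$.
Moreover $y^{\sn(\lambda)}G_\lambda$ is a power series in $y$, and the lexicographically largest monomial in its constant term is $x_0^{\lambda_1}x_1^{\lambda_2}\cdots$.
\end{lemma}

\begin{proof}
Work in the abelian category of parabolic sheaves with an endomorphism.
Its Ext groups are the cohomology of the cone of $[\phi,-]$ acting on the usual $\mathrm{R}\!\Hom$.
So its Euler form vanishes, and Serre duality identifies $\Ext^2(F,P)$ with the dual of $\Hom(P,F\otimes\omega)$.
Therefore
\begin{equation}
\label{eq:serre}
|\Ext^1(F,P)|\,/\,|\Hom(F,P)|=|\Hom(P\otimes\omega^{-1},F)| .
\end{equation}

For a pair $P$, put $A_P=\sum_E|\Hom(P,E)|\wt(E)/|\Aut E|$, summed over admissible pairs.
Thus $A_0=A$, and $A_P=A^+$ for $P=\mc{O}[\phi]/(\phi^n)$.
A map $P\to E$ factors uniquely as a generically surjective map $f\colon P\to P'$ followed by the inclusion of a subbundle.
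The datum $(P',f)$ has no automorphisms.
If $P'$ is admissible, then $E$ is admissible exactly when $F=E/P'$ is.
The extensions of $F$ by $P'$ have total mass $|\Ext^1(F,P')|\big/|\Hom(F,P')||\Aut F|$.
So, provided that every $P'$ is admissible, \eqref{eq:serre} gives
\begin{equation}
\label{eq:recursion}
A_P=\sum_{(P',f)}\wt(P')\,A_{P'\otimes\omega^{-1}} .
\end{equation}

Start from $P=\mc{O}[\phi]/(\phi^n)$ and iterate until $P'=0$.
We obtain $Z=\sum\prod_i\wt(P_i)$, summed over finite chains of nonzero pairs with generically surjective maps
\[
\mc{O}[\phi]/(\phi^n)\to P_0,\qquad P_0\otimes\omega^{-1}\to P_1,\qquad P_1\otimes\omega^{-1}\to P_2,\quad\dots
\]
Only $i<n$ matters.
Each $P_i$ is generically generated by copies of $\omega^{-i}$, whose underlying bundle is $\omega_C(D)^{-i}$.
So $P_i$ is admissible, as \eqref{eq:recursion} requires.

The ranks $\lambda_{i+1}$ of the $P_i$ form a partition.
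The sheaf $\Lambda_i=P_i\otimes\omega^i$ is a $\phi$-stable parabolic lattice in $\bF_q(C)[\phi]/(\phi^{\lambda_{i+1}})$.
The conditions on the chain say that $1\in\Lambda_0$ and that $\Lambda_{i-1}$ projects into $\Lambda_i$.
In particular $\Lambda_i$ contains the standard lattice $\mc{O}[\phi]/(\phi^{\lambda_{i+1}})$.
These conditions are local, so the sum over chains of shape $\lambda$ is a product over closed points.

Let $\zeta_\lambda(q,y)$ count local chains at an unmarked rational point by their total length over the standard chain.
At a marked point, write the elementary divisors of $\Lambda_i$ over the standard lattice as $a_{ic}/N\ge0$, and let $V_\lambda$ be the sum over local chains of $\prod_{i,c}x_{i+a_{ic}}$.
Since $\omega^{-i}=\omega_C(D)^{-i}\otimes\mc{O}(\frac iND)$, chains of shape $\lambda$ contribute
\[
y^{(1-g)|\lambda|-(2g-2+k)\sn(\lambda)}\prod_{o\notin D}\zeta_\lambda(q^{\deg o},y^{\deg o})\prod_jV_\lambda[X_j].
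\]
Putting $G_\lambda=y^{-\sn(\lambda)}V_\lambda/\zeta_\lambda$ gives the formula.
The statement about the constant term follows from $a_{ic}\ge0$.

Finally, the coefficient of $x_0^{|\lambda|}$ counts the local chains in which every $P_i$ is an ordinary bundle.
For these, a map $P_{i-1}\otimes\omega^{-1}\to P_i$ is locally the same as a map $P_{i-1}\otimes\omega_C^{-1}\to P_i$.
So that coefficient in $V_\lambda$ is $y^{\sn(\lambda)}\zeta_\lambda$.
\end{proof}

\subsection{The local factors}

We identify $\zeta_\lambda$ and $G_\lambda$ by computing $Z$ in another way on $\bP^1$.
Let $I$ run over admissible indecomposable parabolic bundles, and let $q_I$ be the size of the residue field of $\End I$.
The group $\mathrm{GL}_e(\bF_q)$ acts on $q^{e^2-e}$ nilpotent matrices, so the Krull--Schmidt theorem gives
\[
A=\prod_If_{q_I}(\wt I),\qquad f_q(u)=\sum_{e\ge0}\frac{q^{e^2-e}}{|\mathrm{GL}_e(\bF_q)|}u^e .
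\]
To obtain $A^+$, replace $\wt I$ by $|H^0(I)|\wt I$.
Since $f_q(qu)=f_q(u)/(1-u)$, we get
\begin{equation}
\label{eq:KS}
Z=\prod_I\ \prod_{i\ge0,\ q_I^i<|H^0(I)|}\big(1-q_I^i\wt I\big)^{-1}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:Z}]
Put $(q_1,q_2)=(qy,y^{-1})$, so that
\[
-\frac1M=\frac y{(1-y)(1-qy)}=\sum_{\chi\ge1}\frac{q^\chi-1}{q-1}\,y^\chi .
\]
Let $\kappa_\lambda$ be the coefficient of $\prod_jG_\lambda[X_j]$ in Lemma~\ref{lem:chains} for $C=\bP^1$.

\emph{Two marked points.}
The indecomposables are the line bundles $\mc{O}(a,b)=\mc{O}(\frac aN[0]+\frac bN[\infty])$ with $0\le a<N$ and $b\in\bZ$.
They satisfy $h^0=\max(\chi,0)$.
So \eqref{eq:KS} gives
\begin{equation}
\label{eq:two}
\sum_\lambda\kappa_\lambda G_\lambda[X]G_\lambda[Y]=\Exp[-XY/M].
\end{equation}
In each degree the right side is a nondegenerate tensor on the space of symmetric polynomials, and the number of terms on the left is the dimension of that space.
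Hence the $G_\lambda$ are symmetric and form a basis, and $\kappa_\lambda\neq0$.

\emph{Three marked points.}
Add the point $1$, and keep the terms in which its flag consists of one line.
An object of this kind is a sum of $s$ bundles $\mc{O}(a_i,b_i)$ with a line in the fiber at $1$.
If one summand maps nontrivially to another, some such map is nonzero at $1$, and an automorphism can be used to split off a summand.
So the object is indecomposable exactly when there are no such maps and the line has all its coordinates nonzero.
It is then determined by its summands, and its endomorphisms are scalars.

The absence of maps means that, after reordering,
\[
0\le a_1<\dots<a_s<N,\qquad b_1>\dots>b_s>b_1-N .
\]
There is one such sequence for each total degree and each choice of $s$ distinct residues modulo $N$ for the $a_i$ and for the $b_i$.
The underlying line bundles differ in degree by at most one, so again $h^0=\max(\chi,0)$.
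Let $\beta_\lambda$ be the coefficient of $x_0^{|\lambda|-1}x_1$ in $G_\lambda$.
Then \eqref{eq:KS} gives
\begin{equation}
\label{eq:three}
\sum_\lambda\kappa_\lambda\beta_\lambda G_\lambda[X]G_\lambda[Y]=-\frac1M\Exp[-XY/M]\sum_{s\ge1}e_s[X]e_s[Y].
\end{equation}

\emph{Conclusion.}
By the definition of $D_0$, the operator $(1-D_0)/M$ in the alphabet $X$ carries the right side of \eqref{eq:two} to that of \eqref{eq:three}.
So each $G_\lambda$ is an eigenvector of $D_0$.
The eigenvalues of $D_0$ are distinct, because the coefficients of $B_\nu(qy,y^{-1})$ in $y$ determine the lengths of the diagonals of $\nu$.
As $\tH_\nu[1]=1$, we get $G_\lambda=\tH_\nu$ for some $\nu$.
The term of lowest order in $y$ of $\tH_\nu$ is $y^{-\sn(\nu)}s_\nu$, so the last assertion of Lemma~\ref{lem:chains} forces $\nu=\lambda$.

Comparing \eqref{eq:two} with \eqref{eq:cauchy} now gives $\kappa_\lambda=c_\lambda$, that is,
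\[
\prod_{o\in|\bP^1|}\zeta_\lambda(q^{\deg o},y^{\deg o})=\prod_\lambda\zeta_{\bP^1}(q^ay^h).
\]
This holds for every $q$, and so determines the coefficients of $\zeta_\lambda$ by induction on the power of $y$.
Hence $\zeta_\lambda=\prod_\lambda(1-q^ay^h)^{-1}$, and the theorem follows.
\end{proof}

\subsection{Higgs fields with generic residues}

Assume that the characteristic is large.
Fix regular semisimple adjoint orbits $\mc{R}_j\subset\mathfrak{gl}_n(\bF_q)$.
Suppose that the sum of all their eigenvalues is zero, and that for $0<n'<n$ no sum of $n'$ eigenvalues from each orbit is zero.
Let $\rho^j$ be the cycle type of Frobenius on the eigenvalues of $\mc{R}_j$, and let $\epsilon$ be the product of the signs of these permutations.

Consider rank $n$ bundles $E$ with a map $\theta\colon E\to E\otimes\omega_C(D)$ whose residues lie in the $\mc{R}_j$.
By the residue theorem $\theta$ preserves no proper subbundle, so $|\Aut(E,\theta)|=q-1$.

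\begin{proposition}
\label{prop:higgs}
Treating $q$, $y$ and the $\alpha_i$ as monomials in $\Log$, we have
\[
\sum_{(E,\theta)}|\bP H^0(E)|\,y^{\chi(E)}=\epsilon\,q^{\bar g}\Big\langle\Log Z,\ \prod_jp_{\rho^j}[X_j]\Big\rangle .
\]
\end{proposition}

\begin{proof}
If $H^0(E)\ne0$, then $E$ is generically generated by the $\omega_C(D)^{-i}$ with $i<n$, so it is admissible.
The left side is therefore $S^+-S$, where $S=\sum_E\#\{\theta\}\,y^{\chi(E)}/|\Aut E|$ is summed over admissible $E$, and $S^+$ has the extra factor $|H^0(E)|$.
We compute $S$; the computation of $S^+$ is identical, with $A^+$ in place of $A$.

Let $\psi$ be a nontrivial additive character of $\bF_q$.
By Serre duality and Riemann--Roch, the number of $\theta$ with given residues $R_j$ is
\[
q^{n^2(g-1)}\sum_{\phi\in\End E}\psi\Big(\sum_j\tr R_j\phi_{o_j}\Big).
\]
The Fourier transform of a regular semisimple orbit is given by Deligne--Lusztig induction; see \cite[Theorem 7.3.3]{Le} and \cite[\S2.5]{HLRV}.
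We state this formula in symmetric functions.
For a closed point $b\in\mathbb{A}^1$, regard the $b$-primary part of a matrix $\phi$ as a nilpotent matrix $\phi_b$ over the residue field of $b$.
For a Frobenius cycle $c$ of eigenvalues of $\mc{R}_j$, of length $\rho_c$ and containing $\eta_c$, put
\[
\Pi_c=\sum_{u\in\bF_{q^{\rho_c}}}\psi(\Tr\eta_cu)\,p_{\rho_c/\deg u}[X_{j,b(u)}].
\]
Here $b(u)$ is the closed point defined by $u$, and the $X_{j,b}$ are independent alphabets.
Then
\[
\sum_{R\in\mc{R}_j}\psi(\tr R\phi)=\mathrm{sgn}(\rho^j)\,q^{\binom n2}\Big\langle\prod_b\fl(\phi_b)[X_{j,b}],\ \prod_c\Pi_c\Big\rangle .
\]

Let $A^{(d)}$ denote the series $A$ for $C\otimes\bF_{q^d}$, with $y^d$ in place of $y$.
The primary decomposition of $(E,\phi)$ gives
\[
S=\epsilon\,q^{\bar g-1}\Big\langle\exp\sum_b\log A^{(\deg b)}[X_{\bullet,b}],\ \prod_c\Pi_c\Big\rangle ,
\]
where $c$ now runs over the cycles at all marked points.
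Power sums are primitive.
So this pairing is a sum, over set partitions of the cycles, of products over the blocks $\mathsf{B}$ of
\[
\sum_d\frac1d\Big\langle\log A^{(d)},\prod_{c\in\mathsf{B}}p_{\rho_c/d}\Big\rangle\sum_{(s_c)\in(\bZ/d)^{\mathsf{B}}}\ \sum_{\deg u=d}\psi(\Tr u\Sigma_s),\qquad
\Sigma_s=\sum_{c\in\mathsf{B}}\big(\Tr_{\bF_{q^{\rho_c}}/\bF_{q^d}}\eta_c\big)^{q^{s_c}}.
\]
Here $d$ divides every $\rho_c$ with $c\in\mathsf{B}$.
The inner product vanishes unless the cycles of $\mathsf{B}$ have the same total length $n'$ at every marked point.

By M\"obius inversion, the sum over $u$ equals $\sum\mu(d/f)q^f$, taken over those $f\mid d$ for which the trace of $\Sigma_s$ to $\bF_{q^f}$ vanishes.
That trace is a sum of $n'/f$ eigenvalues from each orbit.
It vanishes exactly when $n'=n$ and $f=1$.
So only the partition with one block contributes.
Since $\langle F[p_d],p_\rho\rangle=d^{\ell(\rho)}\langle F,p_{\rho/d}\rangle$, we obtain
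\[
S=\epsilon\,q^{\bar g}\Big\langle\sum_d\frac{\mu(d)}d\log A^{(d)}[p_d],\ \prod_jp_{\rho^j}[X_j]\Big\rangle .
\]
Now subtract this from the formula for $S^+$, and apply Theorem~\ref{thm:Z} over each $\bF_{q^d}$.
\end{proof}

\section{From point counts to weights}
\label{sec:weights}

From now on $C$ is a complex curve.
In this section we assume $k\ge3$ and write $\fS=S_n^k$.

\subsection{Tautological classes}

Let $E$ be a family of bundles on $C$ with full flags at the $o_j$, and let $\bar x$ be $\frac1nc_1(E)$ restricted to a point of $C$.
The \emph{tautological classes} on the base of the family are
\[
x_{j,i}=c_1(\gr_iE_{o_j})-\bar x,\qquad \psi_\ell(\gamma)=\int_\gamma\big(\ch(E)e^{-\bar x}\big)_\ell\quad(\gamma\in H_*(C)).
\]
They have \emph{levels} $1$ and $\ell$ respectively, and they are unchanged when $E$ is twisted by a line bundle from the base.
Let $\Ch_\ell$ be the span of their products of total level at most $\ell$.

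Let $\mc{X}$ be the moduli space of stable parabolic Higgs bundles of rank $n$ and degree $e$, for generic weights, whose residues preserve full flags and are otherwise unconstrained.
It is smooth and semiprojective for the scaling action.
The ordered eigenvalues of the residues give a smooth equivariant map to $\fa=\{\eta\in(\bC^n)^k\mid\sum\eta_{j,i}=0\}$.
We use the following result, whose first part is due to Markman \cite{Mar} and Lee and Lee \cite{LL}.

\begin{theorem}[{\cite[\S8]{HMMS}}]
\label{thm:PC}
The tautological classes generate $H^*(\mc{X})$.
The perverse filtration of the Hitchin map, indexed so that it starts with $P_0$, satisfies $P_\ell=\Ch_\ell$.
\end{theorem}

Restriction to a fiber $\mc{X}_\eta$ is an isomorphism on cohomology, and that cohomology is pure \cite[\S1.3]{HRV15}.
For general $\eta$, restriction commutes with perverse truncation up to the shift by $\dim\fa$.
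So Theorem~\ref{thm:PC} also holds for $\mc{X}_\eta$.

Let $\fa^\circ\subset\fa$ be the set of $\eta$ with distinct entries at each point and with no vanishing proper subsum, as in Proposition~\ref{prop:higgs}.
For $\eta\in\fa^\circ$ the flags are determined by the ordering of the eigenvalues, so $\mc{X}_\eta$ depends only on the class of $\eta$ in $\fa^\circ/\fS$.
The resulting monodromy action of $\fS$ on $H^*(\mc{X}_\eta)$ permutes the $x_{j,i}$ and fixes the $\psi_\ell(\gamma)$.

Write $\xi=\exp(-2\pi\sqrt{-1}\,\eta^0)$ with real parts in $[0,1)$, and take $e=-\sum\eta^0_{j,i}$.
By Deligne's Riemann--Hilbert correspondence \cite{De70}, $\tM=\tM(\xi)$ is biholomorphic to the moduli space of flagged logarithmic connections with residual eigenvalues $\eta^0$.
This gives $\tM$ tautological classes.

\begin{lemma}
\label{lem:deform}
For $\eta\in\fa^\circ$ there is a ring isomorphism $H^*(\mc{X}_\eta)\cong H^*(\tM)$ that matches the tautological classes.
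\end{lemma}

\begin{proof}
Consider flagged bundles of degree $e$ with a logarithmic $\hbar$-connection having residual eigenvalues $\eta$, where $\hbar e+\sum\eta_{j,i}=0$.
A flagged bundle carries one exactly when the analogous linear relation holds for each of its direct summands \cite[\S7]{CB}.
(The obstruction, a linear form on $\End E$, is linear in $(\hbar,\eta)$, so the criterion holds for all $\hbar$.)
In particular the indecomposable flagged bundles form a bounded family.
Choose an open substack $\mc{V}$ of finite type that contains them.

Images of maps between members of $\mc{V}$ have bounded degree.
Let $\Lambda$ be the set of $(\hbar,\eta)$ for which the linear relation fails for every proper nonzero subobject type with degree in this bounded range.
It is the complement of finitely many hyperplanes, so it is connected.
It contains $(1,\eta^0)$ and $\{0\}\times\fa^\circ$.

Let $f\colon\mc{N}\to\Lambda$ be the moduli space of $\hbar$-connections on members of $\mc{V}$.
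Every nonzero map between two of them with the same $(\hbar,\eta)$ is an isomorphism.
So $\mc{N}$ is a separated algebraic space, and $f$ is smooth.
The underlying flagged bundles are exactly the indecomposable ones, whatever the point of $\Lambda$.
Stratify them by $\dim\End E$.
The part of $\mc{N}$ over a stratum is, as a stack, an affine bundle over the product of that stratum with $\Lambda$.
Hence $f_!\bQ$ has locally constant cohomology.

By Verdier duality, $f_*\bQ$ also has locally constant cohomology and commutes with base change.
The tautological classes are global sections of it, so parallel transport gives the isomorphism.
\end{proof}

Thus $\fS$ acts on $H^*(\tM)$, and dually on $H_c^*(\tM)$.
The next lemma adapts an argument of Shende \cite{Sh}.

\begin{lemma}
\label{lem:W}
The cohomology of $\tM$ is of Hodge--Tate type, and $W_{2\ell}=\Ch_\ell$.
The Springer action of $\prod_jS_{\xi_j}$ on $H_c^*(\tM)$ is the restriction of the action of $\fS$.
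\end{lemma}

\begin{proof}
Choose the universal family so that one graded piece of one flag is trivial.
Then $\bar x$ is a linear combination of the $x_{j,i}$, so omitting it from the definitions does not change $\Ch_\bullet$.

Let $\Sigma$ be the complement in $C$ of small discs around the $o_j$, and put $\mc{Y}_j=[\xi_jU/B]\simeq BT$.
Model $\Sigma$ and $S^1$ by simplicial sets.
The universal local system gives a map between the following diagrams of simplicial schemes:
\[
\Big(\Sigma\times\tM\leftarrow\coprod_jS^1\times\tM\to\coprod_j\tM\Big)\longrightarrow\Big(BG\leftarrow\coprod_jS^1\times\mc{Y}_j\to\coprod_j\mc{Y}_j\Big).
\]
On homotopy pushouts we get a map $C\times\tM\to\mc{Q}$.
It respects mixed Hodge structures when $H^*(C)$ is given type $(0,0)$.
The logarithm of the monodromy specified by $\eta^0$ glues the tautological bundles to a topological bundle on $\mc{Q}$, and its pullback is $E$.

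Consider the Mayer--Vietoris sequence
\[
\bigoplus_jH^{2\ell-2}(\mc{Y}_j)\to H^{2\ell}(\mc{Q})\to H^{2\ell}(BG)\oplus\bigoplus_jH^{2\ell}(\mc{Y}_j).
\]
It shows that $\ch_\ell$ lies in $W_{2\ell}$, and lies in the Hodge filtration $F^\ell$ modulo the image of the first term.
That image pulls back to the point class of $C$ times polynomials of degree $\ell-1$ in the $x_{j,i}$.
So over $\bC$ we may alter each generator of level $\ell$, by terms of lower level, to put it in $W_{2\ell}\cap F^\ell$.

Hence $\Ch_\ell\subset W_{2\ell}$ and $H^*(\tM)=\Ch_\ell+F^{\ell+1}$ for all $\ell$.
It follows that $h^{a,b}=0$ for $b>a$, so by Hodge symmetry the structure is Hodge--Tate.
Then $W_{2\ell}\cap F^{\ell+1}=0$, which gives $W_{2\ell}=\Ch_\ell$.

The Springer action on $H^*(\tM)$ is by ring automorphisms and permutes the $x_{j,i}$.
It fixes the $\psi_\ell(\gamma)$, since they do not depend on the flags.
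So it is the restriction of the action of $\fS$.
Its action on $H_c^*(\tM)$ is the dual one, because it respects products and is trivial on the top degree.
Indeed, the locus of regular local monodromies is dense by \S\ref{subsec:varieties}, and the action is trivial there.
\end{proof}

\subsection{The equivariant formula}

Put $V^{i,a}=\gr^W_{2i}H_c^a(\tM)$.
Let $\epsilon$ be the sign character of $\fS$.

\begin{theorem}
\label{thm:equivariant}
For generic $\xi$ and $k\geq 3$ we have
\[
\sum_{i,a}y^it^a\Frob(V^{i,a}\otimes\epsilon)=(yt^2)^{\bar g}\,\bH_{n,k}\big(-t\sqrt y,\,1/\sqrt y\big).
\]
\end{theorem}

\begin{proof}
Over $\fa^\circ/\fS$ the spectral curves are integral and locally planar, of arithmetic genus $\bar g$.
Their relative compactified Jacobian is the smooth space $\mc{X}|_{\fa^\circ}/\fS$ \cite{BNR}.
Let $\mc{H}^{[s]}\to\fa^\circ/\fS$ be their relative Hilbert scheme of $s$ points.
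Dualizing ideal sheaves identifies it with the space of $(E,\theta)$ with $\chi(E)=s+1-\bar g$ together with a point of $\bP H^0(E)$.

For such a family, the Macdonald formula of \cite[Theorem 1 and Corollary 2]{MS} and \cite{MY} describes two direct images on the base of the family of curves.
Let $\mathrm{IC}_i$ be the intermediate extension of the $i$th exterior power of the first cohomology of the smooth curves.
Then the direct image of $\bQ$ from the compactified Jacobian is $\bigoplus_i\mathrm{IC}_i[-i]$, and the one from $\mc{H}^{[s]}$ is $\bigoplus_{i+l\le s}\mathrm{IC}_i[-i-2l](-l)$.
Pushing forward to $\fa^\circ/\fS$, we get over a dense open subset an isomorphism of variations of Hodge structure
\begin{equation}
\label{eq:macdonald}
H_c^a(\mc{H}^{[s]}_\eta)\cong\bigoplus_{i+l\le s}\gr^P_iH_c^{a-2l}(\mc{X}_\eta)(-l).
\end{equation}
So the left side is pure of weight $a$, and its monodromy factors through $\fS$.
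By Theorem~\ref{thm:PC}, Lemmas~\ref{lem:deform} and~\ref{lem:W}, and Poincar\'e duality, $\gr^P_iH_c^a(\mc{X}_\eta)\cong V^{i,a}$ as $\fS$-modules.

Fix $s$, spread out, and reduce to a finite field $\bF_{q_0}$ of large characteristic.
Purity and the description of the monodromy persist for the $\ell$-adic direct images \cite{De74}.
We obtain an operator $\Phi$ on $H_c^a(\mc{H}^{[s]}_\eta)$ that commutes with $\fS$ and has eigenvalues of absolute value $q_0^{a/2}$.
At an $\bF_{q_0^\nu}$-point of our open subset whose Frobenius class is $\sigma\in\fS$, the fiber of $\mc{H}^{[s]}$ has $\sum_a(-1)^a\tr(\sigma\Phi^\nu\mid H_c^a)$ points.
Every $\sigma$ occurs for all large $\nu$.

Proposition~\ref{prop:higgs} gives a second expression for this number, which is a polynomial in $q_0^\nu$ and the $\alpha_i^\nu$.
The functions $\nu\mapsto c^\nu$ are linearly independent.
So in the resulting identity we may replace each $c^\nu$ with $|c|=q_0^{a/2}$ by $v^a$.
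This sends $q\mapsto v^2$ and $\alpha_i\mapsto v$.

Under this substitution the series in Theorem~\ref{thm:Z} becomes $\Omega_k$ at $(z,w)=(v\sqrt y,1/\sqrt y)$, because
\[
\frac{(z^{2a+1}-w^{2l+1})^{2g}}{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}=y^{(1-g)(2l+1)}\frac{(1-v^{2a+1}y^h)^{2g}}{(1-v^{2a+2}y^h)(1-v^{2a}y^h)} .
\]
Summing over $s$ and using \eqref{eq:macdonald}, we find
\[
y^{1-\bar g}\,\frac{\sum_{i,a}y^i(-v)^a\tr(\sigma\mid V^{i,a})}{(1-y)(1-v^2y)}=\epsilon(\sigma)\,v^{2\bar g}\,\frac{y\,\langle\bH_{n,k}(v\sqrt y,1/\sqrt y),\,p_\sigma\rangle}{(1-y)(1-v^2y)},
\]
where $p_\sigma=\prod_jp_{\rho^j}[X_j]$ records the cycle types of $\sigma$.
Now put $v=-t$.
\end{proof}

\section{Stokes matrices and unipotent punctures}
\label{sec:twist}

All isomorphisms of complexes in this section are built from adjunction maps and duality.
They therefore hold for mixed Hodge modules, and are equivariant for the symmetries present.

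\subsection{One step of the comparison}

Let $V=\bC^n$ and let $H\subset V$ be a hyperplane.
Let $\mc{U}'$ be the variety of pairs $(u,\ell)$ with $u\in\mc{U}$ and $\ell\not\subset H$ a line fixed by $u$.
It is a product of an affine space with the unipotent variety of $\mathrm{GL}_{n-1}$.
So $\mc{U}$ and $\mc{U}'$ are both rationally smooth of dimension $d=n(n-1)$.

Let $\mc{Z}$ be the smooth $d$-dimensional variety of injective maps $H\to V$.
Restriction of $u$ to $H$ gives maps $p\colon\mc{U}\to\mc{Z}$ and $p'\colon\mc{U}'\to\mc{Z}$.
The stratification in the next proof is the one used for gamma sheaves by Cheng and Ng\^o \cite{CN}.

\begin{lemma}
\label{lem:step}
We have $p'_!\bQ\cong p_!\bQ$.
\end{lemma}

\begin{proof}
Forgetting $\ell$ gives a pullback map $p_*\bQ\to p'_*\bQ$.
Its Verdier dual is a map $\tau\colon p'_!\bQ\to p_!\bQ$, and we show that $\tau$ is an isomorphism.

For $\gamma\in\mc{Z}$ let $K_\gamma\subset H$ be the largest subspace with $\gamma K_\gamma\subset K_\gamma$.
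Let $\mc{D}_j\subset\mc{Z}$ be the locus $\dim K_\gamma=j$, and let $\mc{Z}_j\subset\mc{D}_j$ be the closed subset where $\gamma$ is unipotent on $K_\gamma$.
Fibering over the Grassmannian of $H$ shows that $\mc{D}_j$ and $\mc{Z}_j$ are irreducible, of codimensions $j$ and $2j$ in $\mc{Z}$.

We use a fact from linear algebra.
Let $A$ be an endomorphism of an $m$-dimensional space, let $c$ be a linear form, and let $K$ be the largest $A$-stable subspace of $\ker c$.
The polynomial
\[
\det(x-A-b\otimes c)=\det(x-A)\big(1-c(x-A)^{-1}b\big)
\]
is an affine function of the vector $b$.
Its linear part has kernel $K$, and its values are multiples of $\det(x-A|_K)$.
So they are all the monic multiples of degree $m$.
Hence the $b$ for which $A+b\otimes c$ is unipotent form an affine space of dimension $\dim K$ if $A|_K$ is unipotent, and there are none otherwise.

We apply this twice.
First, the extensions of $\gamma$ to $V$ form a family $A+b\otimes c$ with $\ker c=H$ and $K=K_\gamma$.
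This describes the fiber of $p$.
Second, fix $v_0\notin H$ and write $\gamma=A+v_0\otimes c$ with $A\in\End H$ and $c\in H^*$.
For $b\in H$, the extension of $\gamma$ that fixes $v_0-b$ acts on the quotient by that vector, identified with $H$, as $A+b\otimes c$.
Again $K=K_\gamma$, and this describes the fiber of $p'$.

So over $\mc{D}_j$ both $p$ and $p'$ are $\mathbb{A}^j$-bundles over $\mc{Z}_j$.
The restriction of $\tau$ to $\mc{D}_j$ is therefore an endomorphism of $\bQ_{\mc{Z}_j}[-2j](-j)$, that is, a scalar.

Suppose that this scalar is zero.
Remove from $\mc{Z}$ the strata $\mc{D}_i$ with $i>j$, so that $\mc{D}_j$ becomes closed.
By duality, the pullback map from the cohomology of $\mc{U}$ with supports in $p^{-1}\mc{D}_j$ to that of $\mc{U}'$ with supports in $p'^{-1}\mc{D}_j$ vanishes.
Then the cycle class of $\mc{D}_j$ pulls back to zero under $p'$.
But $p'^{-1}\mc{D}_j$ has dimension $(d-2j)+j$, so it has the expected codimension $j$.
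As $\mc{Z}$ is smooth, the pullback is a positive multiple of its fundamental class \cite[\S8.2, \S19.2]{Fu}.
This is a contradiction.
\end{proof}

\subsection{The full comparison}

We regard $\mc{F}=G/U$ as the space of \emph{decorated flags}, that is, full flags with a basis vector in each graded piece.
For $0\le i<n$ let $\mc{W}_i$ be the space of triples $(F,u,F')$ with the following properties.
We have $F\in\mc{F}$ and $u\in\mc{U}$, and $F'_1\subset\dots\subset F'_i$ is a $u$-stable partial flag with $F'_a\oplus F_{n-a}=V$ for all $a\le i$.
Let $\pi_i\colon\mc{W}_i\to\mc{F}\times\mc{F}$ send a triple to $(F,uF)$.
It is equivariant for $G$, and for $T$ acting on the decorations.

Over the standard flag $F$, the fiber of $\mc{W}_0$ is $\mc{U}$.
The fiber of $\mc{W}_{n-1}$ is $U\times U^-$, with $u=u_+u_-u_+^{-1}$ and $uF=u_+u_-U$.
So the following is Theorem~\ref{thm:main2}.

\begin{theorem}
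\label{thm:twist}
We have $\pi_{0!}\bQ\cong\pi_{n-1\,!}\bQ$, equivariantly for $G\times T$.
\end{theorem}

\begin{proof}
Since $\det u=1$, the decorated flag $uF$ depends only on the restriction of $u$ to $H=F_{n-1}$.
So Lemma~\ref{lem:step} gives $\pi_{0!}\bQ\cong\pi_{1!}\bQ$.

For general $i$, map $\mc{W}_i$ and $\mc{W}_{i+1}$ to the space of $(F,uF,F'_1\subset\dots\subset F'_i)$.
We have $V=F'_i\oplus F_{n-i}$.
The restriction of $u$ to $F'_i$ is determined by the point of this base.
Indeed, each of $F$ and $uF$ induces on $F'_i$ a decorated flag opposite to $F'$, hence a basis, and $u$ carries one basis to the other.
We restrict the base to the locus where this map is unipotent.

Giving $u|_{F_{n-i}}$ is the same as giving the induced unipotent map on $V/F'_i$, which must carry the image of $F$ to the image of $uF$.
So over this base $\mc{W}_i$ and $\mc{W}_{i+1}$ are pulled back from the spaces $\mc{W}_0$ and $\mc{W}_1$ for $V/F'_i$.
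Base change gives $\pi_{i!}\bQ\cong\pi_{i+1\,!}\bQ$.
\end{proof}

\begin{theorem}
\label{thm:wild}
The cohomology of the generic wild character variety $\mc{M}$ is of Hodge--Tate type, and $WH(\mc{M};y,t)$ is given by the formula of Theorem~\ref{thm:main1}.
\end{theorem}

\begin{proof}
Adding a point with $r_j=0$ and $\xi_j=1$ does not change $\mc{M}$.
It does not change the formula either, since pairing with $h_n$ is evaluation at $X_j=1$ and $\tH_\lambda[1]=1$.
So we may assume $k+r\ge3$.

Fix $j$ with $s=r_j>0$, and consider the space
\[
\mc{B}=\{(F^0,\dots,F^s,\gamma)\in\mc{F}^{s+1}\times G\mid\gamma F^0=F^s\xi_j\}/T,
\]
which maps to $G$ by $\gamma$.
We form two spaces over $\mc{B}$, by choosing for each $i$ a point over $(F^{i-1},F^i)$ in $\mc{W}_0$ or in $\mc{W}_{n-1}$ respectively.

In the first space we have unipotent $u_i$ with $u_iF^{i-1}=F^i$.
The element $\gamma'=(u_s\cdots u_1)^{-1}\gamma$ satisfies $\gamma'F^0=F^0\xi_j$.
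So this space is $\mc{U}^s\times\tY(\xi_j)$, mapping to $G$ by multiplication.

In the second space, $F^0$ and the first opposite flag determine an element $\gamma_0\in G$ that carries the standard pair of flags to them.
The successive flags are then $\gamma_0S_1U$, $\gamma_0S_1S_2B^-$, $\gamma_0S_1S_2S_3U$, and so on, for unique $S_{2i-1}\in U^-$ and $S_{2i}\in U$.
The last factor $S_{2s}$ is defined by $\gamma=\gamma_0S_1\cdots S_{2s}\xi_j\gamma_0^{-1}$.
So this space is $Y_j$.

Theorem~\ref{thm:twist} and the K\"unneth formula over $\mc{B}$ now give an equivariant isomorphism
\[
\mon_!\bQ_{Y_j}\cong\mon_!\bQ_{\mc{U}^{r_j}\times\tY(\xi_j)} .
\]
By base change, $H_c^*(\mc{M}(Y_1,\dots,Y_k))$ depends only on the equivariant complexes $\mon_!\bQ_{Y_j}$.
We may therefore replace each pole with $r_j>0$ by one flagged puncture and $r_j$ punctures with $Y=\mc{U}$.

Let $\tM$ be the flagged variety with these $k+r$ punctures, with $\xi=1$ at the new ones.
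Let $\delta$ be the sum of the $\delta_j$ over the $j\le k$ with $r_j=0$.
By Springer theory, $H_c^*(\mc{M})[-2\delta](-\delta)$ is the part of $H_c^*(\tM)$ that transforms by the sign of $S_{\xi_j}$ at these points and is $S_n$-invariant at each new puncture.
Lemma~\ref{lem:W} shows that it is Hodge--Tate, and that we may compute it with Theorem~\ref{thm:equivariant}.
After the twist by $\epsilon$, taking this part amounts to pairing with the $h_{\mu^j}$ and with $r$ copies of $e_n$.
Finally, $\dim\tM-2\delta=\dim\mc{M}$.
\end{proof}

By \eqref{eq:special}, pairing with $r$ copies of $e_n$ has the same effect as multiplying the summand of $\Omega_k$ by $\prod_\lambda(-z^{2a}w^{2l})^r$ and the result by $(-1)^{rn}$.
This is the form in which the conjecture is stated in \cite{HMW}.

\section{Consequences for zonotopal algebras}
\label{sec:applications}

Take $g=0$, $m\ge1$, and a single pole with $r=m+1$.
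Then $\frac12\dim\mc{M}=m\binom n2-n+1$ is the genus $\mathsf{g}$ of the graph $K_n^m$.
The group $S_n$ at the flagged puncture commutes with the other symmetric groups in the last proof, so it acts on $\gr^WH^*(\mc{M})$.

From here on $q$ and $t$ denote the Macdonald parameters $(q_1,q_2)$, and $\nabla\tH_\lambda=q^{\sn(\lambda')}t^{\sn(\lambda)}\tH_\lambda$.
Define symmetric functions $\mathbb{D}^m_n$ of degree $n$ by
\begin{equation}
\label{eq:D}
\sum_{n\ge1}(-1)^{(m+1)n}\,\mathbb{D}^m_n(q,t)=-M\Log\sum_{n\ge0}(-1)^{(m+1)n}\,\nabla^{m+1}h_n[-X/M].
\end{equation}
Let $\omega$ now denote the usual involution on symmetric functions.

\begin{corollary}
\label{cor:zonotopal}
The cohomology of $\mc{M}$ is even, and the following hold.
\begin{enumerate}
\item We have $\mathbb{D}^m_n(q,t)=\sum_{i,j}q^{\mathsf{g}-j}t^{i-j}\,\omega\Frob\gr^W_{2i}H^{2j}(\mc{M})$.
In particular $\mathbb{D}^m_n$ is a Schur positive polynomial, and it is symmetric in $q$ and $t$.
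\item The pure part $\bigoplus_jW_{2j}H^{2j}(\mc{M})$ is isomorphic to $\mc{P}(K_n^m)$ as a graded $S_n$-module.
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{eq:cauchy} and \eqref{eq:special}, $\mathbb{D}^m_n(z^2,w^2)$ is the pairing of $\bH_{n,m+2}$ with $e_n$ in $m+1$ of its alphabets.
Evenness and part (1) follow from the proof of Theorem~\ref{thm:wild} and Poincar\'e duality.

For (2), put $t=0$ in \eqref{eq:D}.
Only partitions with one row survive, and $c_{(n)}\tH_{(n)}$ becomes $(-1)^nq^{-\binom n2}h_n[X/(1-q)]$.
So the right side becomes
\begin{equation}
\label{eq:t0}
(q-1)\Log\sum_n(-1)^{mn}q^{m\binom n2}h_n[X/(1-q)].
\end{equation}
Let $P_n(q)$ be the graded Frobenius characteristic of $\mc{P}(K_n^m)$.
By \cite[Theorem 1.2 and \S5.4]{RRT}, its coefficient of $m_\lambda$ is the quantum DT invariant of the quiver with $m+1$ loops at each vertex and $m$ arrows from each vertex to each other one.
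The factorization that defines these invariants \cite{Ef} reads
\[
\sum_n(-1)^{mn}q^{-m\binom n2}h_n\Big[\frac X{1-q}\Big]=\Exp\Big[\frac1{1-q}\sum_{n\ge1}(-1)^{mn}q^{-m\binom n2}P_n(q)\Big].
\]
Replace $q$ by $q^{-1}$, and then $X$ by $-X/q$.
Comparing with \eqref{eq:t0} gives $\mathbb{D}^m_n(q,0)=q^{\mathsf{g}}\,\omega P_n(q^{-1})$.
By (1), this is the assertion.
\end{proof}

For these quivers, $\langle\mathbb{D}^m_n(q,t),e_\lambda\rangle$ is thus a symmetric polynomial in $q$ and $t$ with nonnegative integer coefficients.
At $t=0$ it is the quantum DT invariant of dimension vector $\lambda$, written in reverse.
At $(q,t)=(1,0)$ it counts the $S_\lambda$-orbits of break divisors on $K_n^m$.
For another recent link between these zonotopal algebras and quiver varieties, see \cite{LRV}.

\end{document}
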